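\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\slope}{slope}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\lk}{lk}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title{The Upsilon invariant and the cusp shape of hyperbolic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cusp shape of a hyperbolic knot determines its $\Upsilon$ function, up to an error controlled by the volume and the systole. In particular, three times the integral of $\Upsilon$ approximates the natural slope.
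\end{abstract}
\maketitle

\section{Overview}
Relating Floer homology to hyperbolic geometry is a long-standing problem in low-dimensional topology, and few quantitative results are known. For closed manifolds, Lin and Lipnowski \cite{LL} bounded the Fr{\o}yshov invariants in terms of the volume, the injectivity radius and a spectral gap.

For knots, there is a model result about a classical invariant. Let $K\subset S^3$ be hyperbolic, and let $\mu,\lambda\in\C$ be the translations of the cusp given by the meridian and the Seifert longitude. The \emph{natural slope} of $K$ is $\slope(K)=\operatorname{Re}(\lambda/\mu)$. Davies, Juh\'asz, Lackenby and Tomasev \cite{DJLT} proved that the signature satisfies
\begin{equation}\label{eq:DJLT}
|2\sigma(K)-\slope(K)|\le C\vol(K)\inj(K)^{-3},
\end{equation}
where $\inj(K)$ is the injectivity radius outside the maximal cusp. We ask whether the concordance invariants of knot Floer homology obey a similar law. To our knowledge this has been open, with one exception: the value $\Upsilon_K(1)$ can be treated by applying the inequality of \cite{OSSunoriented} to the spanning surface built in \cite{DJLT}.

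Our starting point is the work of Borodzik and Teragaito \cite{BT}, which builds on \cite{Tange}. They study the number $-3\int_0^2\Upsilon_K$. For an algebraic knot with multiplicity sequence $(m_1,\dots,m_N)$ it equals $\sum m_i^2-N$, and they use its integrality to show that certain hyperbolic knots are not concordant to combinations of algebraic knots. Now $\sum m_i^2$ is the change of self-intersection under the resolution, and $N$ is the number of blow-ups. So the formula says that $-3\int\Upsilon$ is a framing, up to an error that measures the complexity of the knot. We show that in this form it extends to hyperbolic knots, and in fact to all knots.

Let $\sys(K)$ be the length of the shortest closed geodesic in $S^3\setminus K$, or $1$ if that length exceeds $1$. Our main result is as follows.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that for every hyperbolic knot $K$ and every $t\in[0,2]$,
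\[
\left|\Upsilon_K(t)-\frac{t(2-t)}{4}\slope(K)\right|\le C\,\frac{\vol(K)}{\sqrt{\sys(K)}}.
\]
Consequently, $\left|3\int_0^2\Upsilon_K(t)\,dt-\slope(K)\right|\le 6C\vol(K)/\sqrt{\sys(K)}$. The first inequality fails if $\sqrt{\sys(K)}$ is replaced by $\sys(K)^{\beta}$ with $\beta<\frac12$.
\end{theorem}

\begin{proof}[Plan of the proof]
Suppose that the exterior of $K$ has a triangulation with $T$ tetrahedra, and let $t=2k/b$. Consider the flat line bundle with holonomy $e^{2\pi ik/b}$ around $K$, and a section $s$ that is affine on each tetrahedron. The zero set of $s$ is a link $J$. The set $\{s^b>0\}$ is a surface made of $O(bT)$ polygons, and it joins a $k$-strand cable of $K$ to a $b$-strand cable of $J$.

We compare the $\Upsilon$ functions of the two cables at $2/b$. At this parameter the surface contributes only $O(T)$, whatever $b$ is. By Chen's cabling inequality, the first cable records $\Upsilon_K(t)$, while the second records $\Upsilon_J(2)=0$. Hence the knot type of $J$, over which we have no control, drops out. The remaining terms come from the cabling coefficients, and they add up to a parabola.

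Finally, we triangulate the exterior of a hyperbolic knot with $O(\vol/\sqrt{\sys})$ tetrahedra, in a way that identifies the coefficient of the parabola with the natural slope.
\end{proof}

The argument has a version for arbitrary knots. Let $c(K)$ be the least number of tetrahedra in a triangulation of the exterior of $K$ in which a meridian is a simple closed edge path on the boundary.

\begin{theorem}\label{thm:all}
There is a constant $C$ such that for every knot $K$ and every $t\in[0,2]$,
\[
\left|\Upsilon_K(t)-\frac{t(2-t)}{2}\,\sigma(K)\right|\le C\,c(K).
\]
\end{theorem}

The constant does not depend on $t$, and the applications rely on this. Taking $t$ small, we bound the smooth four-genus from below by about $\frac12|\slope(K)|$ whenever the slope dominates the error term. This is twice the bound given by \eqref{eq:DJLT}. Integrating against a suitable weight, we obtain a concordance homomorphism that bounds $c(K)$ from below and counts the blow-ups of an algebraic knot. We also show that Theorem~\ref{thm:all} has no analogue for $\tau$.

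The use of a geometric triangulation with a short boundary curve comes from \cite{DJLT}, and for $b=2$ our surface is essentially their spanning surface. Inequalities for $\Upsilon$ in terms of foams were recently obtained by Ballinger and Dunkerley \cite{BD}. The surface $\{s^b\ge0\}$ is a foam of a similar kind, but our proof does not use their results. We make no attempt to optimize the constants.

The paper is organized as follows. Section~\ref{sec:review} lists the properties of $\Upsilon$ that we need, and Section~\ref{sec:integrals} computes two integrals for algebraic knots. In Section~\ref{sec:norm} we bound $\Upsilon$ by the Thurston norm of an auxiliary link. That link is constructed in Section~\ref{sec:flat}, where we prove Theorem~\ref{thm:all}. Section~\ref{sec:hyperbolic} contains the hyperbolic geometry and proves the inequalities of Theorem~\ref{thm:main}. Applications are given in Section~\ref{sec:applications}. Section~\ref{sec:specific} contains the examples showing that the estimates are sharp.

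\section{Review of the $\Upsilon$ function}\label{sec:review}
We write $g_4$ for the smooth four-genus and $-K$ for the reversed mirror image of $K$. The positive trefoil has signature $-2$. The cable $K_{p,q}$ is the curve $p\lambda+q\mu$ on the boundary of a neighborhood of $K$. It is a link if $p$ and $q$ are not coprime.

Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS} defined a homomorphism $K\mapsto\Upsilon_K$ from the smooth concordance group to the group of continuous piecewise linear functions on $[0,2]$. It satisfies $\Upsilon_K(0)=\Upsilon_K(2)=0$, $\Upsilon_K'(0)=-\tau(K)$ and
\begin{equation}\label{eq:genus}
|\Upsilon_K(t)|\le t\,g_4(K)\qquad\text{for }0\le t\le1.
\end{equation}
The only other Floer-theoretic input to our upper bounds is the following.

\begin{theorem}[Chen {\cite[Theorem 1.1]{Chen}}]\label{thm:chen}
Let $K$ be a knot, and let $p>0$ and $q$ be coprime integers. For $0\le t\le 2/p$,
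\[
\left|\Upsilon_{K_{p,q}}(t)-\Upsilon_K(pt)+\frac{(p-1)q\,t}{2}\right|\le\frac{(p-1)t}{2}.
\]
\end{theorem}

Throughout the paper we put
\[
P(t)=\frac{t(2-t)}{4},\qquad\text{so that}\qquad P(2x)=x(1-x),\qquad\int_0^2P(t)\,dt=\frac13.
\]

\section{Two integrals of $\Upsilon$}\label{sec:integrals}
Let $K$ be an algebraic knot with multiplicity sequence $(m_1,\dots,m_N)$, where only the entries $m_i\ge2$ are listed. By \cite{FK,Tange}, see \cite[Section 3]{BT}, we have $\Upsilon_K=\sum_i\Upsilon_{m_i}$, where
\[
\Upsilon_m(t)=-j(j+1)-\tfrac12m(m-1-2j)t\qquad\text{for }\tfrac{2j}{m}\le t\le\tfrac{2j+2}{m}.
\]
Let $f$ be the $1$-periodic function that equals $x(1-x)$ on $[0,1]$. Expanding $f(mx)=(mx-j)(1+j-mx)$ gives $\Upsilon_m(2x)=-m^2x(1-x)+f(mx)$. Therefore
\begin{equation}\label{eq:algebraic}
\Upsilon_K(t)=-\Big(\sum_{i=1}^N m_i^2\Big)P(t)+\sum_{i=1}^Nf(m_it/2).
\end{equation}
Thus $\Upsilon_K$ is a parabola plus one bounded term for each blow-up. The mean value of $f$ is $\frac16$, so integration recovers the formula used in \cite{BT}:
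\begin{equation}\label{eq:integral}
-3\int_0^2\Upsilon_K(t)\,dt=\sum_{i=1}^N m_i^2-N.
\end{equation}
A second integral removes the parabola and keeps the error term.

\begin{definition}
For any knot $K$, set $\displaystyle\Lambda(K)=\int_0^2\Upsilon_K(t)\,(3+\pi^2\cos\pi t)\,dt$.
\end{definition}

\begin{lemma}\label{lem:Lambda}
We have $\int_0^2P(t)(3+\pi^2\cos\pi t)\,dt=0$. If $K$ is algebraic, then $\Lambda(K)=N$.
\end{lemma}

\begin{proof}
Integration by parts gives $\int_0^2P(t)\cos\pi t\,dt=-1/\pi^2$, which proves the first claim. For $m\ge2$, the function $f(mt/2)$ has period $2/m$, so it is orthogonal to $\cos\pi t$ on $[0,2]$. Its integral over $[0,2]$ is $\frac13$. Hence each term of the last sum in \eqref{eq:algebraic} contributes $1$.
\end{proof}

\section{$\Upsilon$ and the Thurston norm}\label{sec:norm}
In this section $K\cup J$ is an oriented link in $S^3$, where $K$ is a knot and $J=J_1\cup\dots\cup J_r$ with $r\ge0$. Put $\ell=\lk(K,J)$. In the first cohomology of the link exterior, consider the classes
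\[
\phi_K=\lk(\,\cdot\,,K),\qquad\phi_J=\lk(\,\cdot\,,J).
\]
We denote by $\|\cdot\|$ the Thurston norm \cite{Thurston}. On an integral class, it is the minimum of $\chi_-(F)$ over dual surfaces $F$, where $\chi_-$ is the sum of $\max(0,-\chi)$ over the components. It extends to a seminorm on real cohomology.

\begin{lemma}\label{lem:cobordism}
Let $k<b$ be powers of primes, where $k=1$ is allowed. There are a knot $J'$, an integer $q\in\{b\ell,b\ell+1\}$ coprime to $k$, and an integer $q'\in\{k\ell,k\ell+1\}$ coprime to $b$, such that
\[
2g_4\big(K_{k,q}\,\#-J'_{b,q'}\big)\le\|k\phi_K-b\phi_J\|+k+br.
\]
\end{lemma}

\begin{proof}
Of two consecutive integers, at least one is coprime to a given prime power. Choose $q$ and $q'$ accordingly.

Let $F$ be a norm-minimizing surface dual to $\psi=k\phi_K-b\phi_J$. Cap off inessential boundary circles with disks, cap off adjacent boundary circles of opposite orientations with annuli, and discard closed components. These operations preserve the class of $F$ and do not increase $\chi_-$. Afterwards, $F$ meets each boundary torus in coherently oriented parallel curves, of total class $\psi(\mu)\lambda-\psi(\lambda)\mu$. These curves form the cable $K_{k,b\ell}$ and the reverses of the cables $(J_i)_{b,q_i}$, where
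\[
q_i=k\lk(K,J_i)-b\sum_{j\ne i}\lk(J_i,J_j).
\]

Assume first that $r\ge1$. Push $F$ into $S^3\times[0,1]$, so that it becomes a cobordism from $K_{k,b\ell}$ to $\bigcup_i(J_i)_{b,q_i}$.

Join $J_1$ and $J_2$ by an oriented band. Then $b$ parallel copies of the band turn the two cables into a $b$-strand cable of the band sum. The Seifert framings of $J_1$ and $J_2$ combine to the framing $2\lk(J_1,J_2)$ of the band sum. Hence the new cabling coefficient is $q_1+q_2+2b\lk(J_1,J_2)$. After $r-1$ such steps we reach a cable of a knot $J'$ with coefficient
\[
\sum_iq_i+2b\sum_{i<j}\lk(J_i,J_j)=k\ell.
\]
Next, the coefficient of a $p$-strand cable can be raised by one with $p-1$ bands, by inserting the braid $\sigma_1\cdots\sigma_{p-1}$. Doing this at each end if necessary, we obtain a cobordism $\Sigma$ between the knots $K_{k,q}$ and $J'_{b,q'}$ with
\[
-\chi(\Sigma)\le\|\psi\|+b(r-1)+(k-1)+(b-1).
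\]
The surface $\Sigma$ has no closed components, so it has at most two components. If there are two, join them by a tube. The resulting connected cobordism has genus at most $1-\chi(\Sigma)/2$, which proves the claim.

If $r=0$, then $\ell=0$, and we take $J'$ to be the unknot. The surface $F$, with at most $k-1$ bands added, bounds $K_{k,q}$, and the claim follows again.
\end{proof}

\begin{proposition}\label{prop:norm}
For every $x\in[0,1]$,
\[
\big|\Upsilon_K(2x)+(1-x)\ell\big|\le\|x\phi_K-\phi_J\|+r+5.
\]
\end{proposition}

\begin{proof}
Both sides are continuous in $x$, and the numbers $2^i/3^j$ with $i,j\ge0$ are dense in the positive reals. So we may assume that $x=k/b\in(0,1)$ with $k=2^i$ and $b=3^j$. Let $A=K_{k,q}$ and $B=J'_{b,q'}$ be the knots of Lemma~\ref{lem:cobordism}. By \eqref{eq:genus},
\begin{equation}\label{eq:AB}
|\Upsilon_A(2/b)-\Upsilon_B(2/b)|\le\|x\phi_K-\phi_J\|+1+r.
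\end{equation}
Since $k<b$, Theorem~\ref{thm:chen} applies to both $A$ and $B$ at $t=2/b$. In each case the error in that theorem is less than $1$. Replacing $q$ by $b\ell$, or $q'$ by $k\ell$, causes a further error less than $1$. As $\Upsilon_{J'}(2)=0$, we obtain
\[
\big|\Upsilon_A(2/b)-\Upsilon_K(2x)+(k-1)\ell\big|\le2,\qquad
\big|\Upsilon_B(2/b)+(k-x)\ell\big|\le2.
\]
Hence $\Upsilon_A(2/b)-\Upsilon_B(2/b)$ differs from $\Upsilon_K(2x)+(1-x)\ell$ by at most $4$. We conclude by \eqref{eq:AB}.
\end{proof}

\section{Sections of flat line bundles}\label{sec:flat}
Let $E$ be the exterior of a knot $K$. By a triangulation of $E$ we mean a presentation of $E$ as a union of tetrahedra with affine face identifications. It need not be a simplicial complex.

\begin{definition}
Let $n\in\Z$, and let $a,a'\in H^1(\partial E;\R)$ be the basis dual to $(\mu,\lambda+n\mu)$. A triangulation of $E$ is \emph{$n$-adapted} if $a$ and $a'$ are represented by real simplicial cocycles on $\partial E$ whose values on all edges lie in $[-2,2]$.
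\end{definition}

\begin{lemma}\label{lem:adapted}
If a meridian is a simple closed edge path on $\partial E$, then the triangulation is $n$-adapted for some $n$.
\end{lemma}

\begin{proof}
Cut $\partial E$ along the meridian, and take a shortest edge path that joins the two boundary circles of the resulting annulus. Together with an arc of the meridian, it forms a simple closed edge path. With a suitable orientation, this path represents $\lambda+n\mu$ for some $n$. A push-off of a simple closed edge path meets each edge at most twice. Up to sign, the intersection numbers with push-offs of our two paths are the required cocycles.
\end{proof}

We now construct the auxiliary link. Put $C_0=24^7$.

\begin{proposition}\label{prop:link}
Suppose that $E$ has an $n$-adapted triangulation with $T$ tetrahedra. For any integers $0<k<b$, there is an oriented link $J$ in the interior of $E$, with at most $C_0T$ components, such that
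\[
\lk(K,J)=\lfloor nk/b\rfloor\qquad\text{and}\qquad\|k\phi_K-b\phi_J\|\le5b\,C_0T.
\]
\end{proposition}

\begin{proof}
Put $x=k/b$, $\ell=\lfloor nx\rfloor$ and $y=nx-\ell\in[0,1)$. Let $\widetilde E$ be the infinite cyclic cover of $E$, and let $\theta$ be the deck transformation given by the meridian. We will construct a function $s\colon\widetilde E\to\C$ with
\begin{equation}\label{eq:equivariant}
s\circ\theta=e^{2\pi ix}s,
\end{equation}
that is, a section of the flat line bundle with holonomy $e^{2\pi ix}$.

\emph{Step 1. The section on the boundary.} Let $a,a'$ be cocycles as in the definition, and set $\alpha=xa+ya'$. Then $|\alpha|\le4$ on every edge, and
\[
\alpha(\mu)=x,\qquad\alpha(\lambda)=y-nx=-\ell.
\]
The surface $\partial\widetilde E$ is a cylinder whose first homology is generated by $\lambda$. As $\alpha(\lambda)$ is an integer, $\alpha$ integrates to a map $\vartheta\colon\partial\widetilde E\to\R/\Z$ that is affine on each triangle. It satisfies $\vartheta\circ\theta=\vartheta+x$.

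Subdivide the triangulation barycentrically seven times. It becomes a simplicial complex with $C_0T$ tetrahedra. Each subdivision multiplies the bound on the oscillation of an affine function on a triangle by $\frac23$. Hence a real lift of $\vartheta$ now varies by at most $4(2/3)^7<\frac14$ on each boundary triangle.

\emph{Step 2. The section in the interior.} Put $s=e^{2\pi i\vartheta}$ at the boundary vertices of $\widetilde E$. Choose the values at the other vertices arbitrarily, subject to \eqref{eq:equivariant}, and extend $s$ affinely over the tetrahedra. On each boundary triangle, $s$ and $e^{2\pi i\vartheta}$ take values in a common open half-plane that omits $0$. So $s$ has no zeros on $\partial\widetilde E$, and there it is equivariantly homotopic to $e^{2\pi i\vartheta}$ through functions without zeros.

These properties survive a small equivariant perturbation of the values at the vertices. The two ends of an edge lie in different orbits. We may therefore assume that $s$ has no zeros on the $1$-skeleton, and that $s^b$ is not real at any vertex.

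By \eqref{eq:equivariant}, the function $s^b$ descends to a function $u\colon E\to\C$. Its winding numbers on $\partial E$ are $b\alpha(\mu)=k$ along $\mu$ and $b\alpha(\lambda)=-b\ell$ along $\lambda$.

\emph{Step 3. The link.} Let $J=u^{-1}(0)$. Suppose that the affine map $s$ has a zero in a tetrahedron. Since it has no zeros on the edges, it has rank two, and its zeros in the tetrahedron form a segment joining the interiors of two faces. Thus $J$ is a link in the interior of $E$ with at most $C_0T$ components.

For small $\eta>0$, the set $\{|s|\le\eta\}$ projects to a tubular neighborhood of $J$ that is disjoint from the $1$-skeleton and from $\partial E$. Let $X$ be the complement of its interior in $E$. The map $u/|u|\colon X\to S^1$ defines a class $\psi\in H^1(X;\Z)$. The winding number of $s$ around a component of $J$ is $\pm1$, so we can orient $J$ in such a way that $\psi=-b$ on each of its meridians. Since $\psi(\mu)=k$, we have $\psi=k\phi_K-b\phi_J$. Evaluating on $\lambda$ gives $\lk(K,J)=\ell$.

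\emph{Step 4. The surface.} Let $F=\{p\in X: u(p)\in\R_{>0}\}$. Because $u$ is not real at any vertex, $F$ is a properly embedded cooriented surface dual to $\psi$. Its intersection with a tetrahedron is the union, over the $b$-th roots of unity $\zeta$, of the sets
\[
\{\operatorname{Im}(\bar\zeta s)=0,\ \operatorname{Re}(\bar\zeta s)\ge\eta\}.
\]
Each nonempty set of this form is a plane section of the tetrahedron intersected with a half-space, so it is a convex polygon with at most five sides. Hence $F$ has a cell structure with at most $5bC_0T$ edges, and
\[
\|\psi\|\le\chi_-(F)\le b_1(F)\le5bC_0T.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:parabola}
Put $C_1=30C_0$. If the exterior of $K$ has an $n$-adapted triangulation with $T$ tetrahedra, then
\[
|\Upsilon_K(t)+nP(t)|\le C_1T\quad\text{for all }t\in[0,2],\qquad\text{and}\qquad|2\sigma(K)+n|\le C_1T.
\]
\end{theorem}

\begin{proof}
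Let $x=k/b\in(0,1)$ be rational, and let $J$ be the link of Proposition~\ref{prop:link}. Then $\|x\phi_K-\phi_J\|\le5C_0T$, $r\le C_0T$ and $|\ell-nx|<1$. Proposition~\ref{prop:norm} gives
\[
|\Upsilon_K(2x)+nx(1-x)|\le6C_0T+6.
\]
The first inequality follows by continuity.

For the second one, apply Proposition~\ref{prop:link} and Lemma~\ref{lem:cobordism} with $k=1$ and $b=2$. We obtain a knot $J'$ and an odd integer $q'$ with $|q'-n/2|\le1$ and
\[
2g_4(K\,\#-J'_{2,q'})\le12C_0T+1.
\]
By the cabling formula for the signature \cite{Litherland}, $\sigma(J'_{2,q'})=\sigma(T_{2,q'})=-q'\pm1$. Murasugi's inequality $|\sigma|\le2g_4$ now gives $|\sigma(K)+n/2|\le12C_0T+3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Apply Lemma~\ref{lem:adapted} and Theorem~\ref{thm:parabola} to a triangulation with $c(K)$ tetrahedra. Since $|P|\le1$, we get $|\Upsilon_K-2\sigma(K)P|\le2C_1c(K)$.
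\end{proof}

\section{Triangulating a hyperbolic knot exterior}\label{sec:hyperbolic}
In this section, the word ``bounded'' and the symbol $O(\cdot)$ refer to constants that do not depend on the knot.

\begin{proposition}\label{prop:triangulation}
Let $K$ be a hyperbolic knot, and let $n$ be an integer with $|n+\slope(K)|\le\frac12$. The exterior of $K$ has an $n$-adapted triangulation with $O\big(\vol(K)/\sqrt{\sys(K)}\big)$ tetrahedra.
\end{proposition}

\begin{proof}
\emph{Step 1. The thin parts.} Fix a Margulis constant $\epsilon_0$. The $\epsilon_0$-thin part of $M=S^3\setminus K$ consists of a horoball neighborhood of the cusp and of tubes around short geodesics. The radius of such a tube tends to infinity as the length of its core tends to zero \cite{BM}. So there is a universal $\epsilon_1\in(0,1)$ such that every tube with core shorter than $\epsilon_1$ has radius at least $3$.

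Take the cusp neighborhood and the tubes with cores shorter than $\epsilon_1$, and move their boundaries inwards by distance $1$. Call the results $U_0$ (the cusp) and $U_1,\dots,U_p$ (the tubes). Let $W$ be the complement of their interiors.

A point in the $1$-neighborhood of $W$ either has injectivity radius at least $\min(\epsilon_0,\epsilon_1)/2$, or lies at depth at most $2$ in one of the chosen thin parts. In the case of a tube, it is then at distance at least $1$ from the core. Hence the injectivity radius of $M$ is bounded below on this neighborhood.

It follows that the systoles of the flat tori $\Sigma_i=\partial U_i$ are bounded below, and so are their areas $A_i$. The outer collars of width $1$ of these tori are disjoint, so $\sum A_i\le\vol(K)$.

For $i\ge1$, let $R_i\ge2$ be the radius of $U_i$, let $l_i$ be the length of its core, and let $L_i$ be the length of its meridian on $\Sigma_i$. Then $L_i=2\pi\sinh R_i$ and $A_i=2\pi l_i\sinh R_i\cosh R_i$. Thus $L_i^2\le2\pi A_i/l_i$. As $A_i$ is bounded below, $L_i=O(A_i/\sqrt{\sys(K)})$, and therefore
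\begin{equation}\label{eq:meridians}
\sum_{i=1}^pL_i=O\big(\vol(K)/\sqrt{\sys(K)}\big).
\end{equation}

\emph{Step 2. Making the tori polyhedral.} Fix a small universal constant $\epsilon>0$, and choose a maximal $\epsilon$-separated set on each $\Sigma_i$. A component of the preimage of $U_i$ in $\mathbb H^3$ is convex, and the principal curvatures of its boundary lie in $[\tanh2,\coth2]$. Intersect its supporting half-spaces at the lifts of the chosen points. If $\epsilon$ is small, the intersection lies within distance $\epsilon$ of the component, and each of its faces has diameter $O(\epsilon)$.

The construction is equivariant. It gives a neighborhood $U_i'\supset U_i$ in $M$ that is bounded by a polyhedral torus $\Sigma_i'$. By convexity, the nearest point projection $\pi_i\colon\Sigma_i'\to\Sigma_i$ is a $1$-Lipschitz homeomorphism. Let $W'\subset W$ be the complement of the interiors of the $U_i'$.

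\emph{Step 3. The thick part.} Choose a maximal $\epsilon$-separated set in the $\frac12$-neighborhood of $W$. It has $O(\vol(K))$ points. Each Voronoi cell that meets $W$ is an embedded convex polyhedron of diameter at most $2\epsilon$. By a packing argument, it has a bounded number of faces and meets a bounded number of faces of the $\Sigma_i'$. Cut the cell along the planes of the latter faces. Each resulting piece is convex and lies either in $W'$ or in some $U_i'$.

The intersections between pieces divide the boundary of each piece into a bounded number of convex polygons. Cone these polygons, and then the pieces lying in $W'$, from interior points. This triangulates $W'$ with $O(\vol(K))$ tetrahedra. All edges have length $O(\epsilon)$, and every ball of radius $\epsilon$ meets a bounded number of simplices.

\emph{Step 4. The tubes.} Let $i\ge1$, and let $t_i$ be the number of triangles in $\Sigma_i'$. Divide a straight meridian of $\Sigma_i$ into $O(L_i)$ arcs of length at most $\epsilon$. The preimage of each arc under $\pi_i$ has diameter $O(\epsilon)$, so it meets a bounded number of triangles. Hence the meridian is homotopic in $\Sigma_i'$ to an edge loop of length $O(L_i)$.

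The vertices have bounded valence, so a push-off of this loop crosses $O(L_i)$ edges. Its algebraic intersection numbers with the edges form an integral cocycle. This cocycle determines an embedded normal multicurve that has $O(L_i)$ arcs and is homologous to the meridian. One component $\gamma$ of the multicurve is a meridian.

Now decompose $U_i'$ into a collar $\Sigma_i'\times[0,1]$, a meridian disk attached along $\gamma\times\{1\}$, and a ball. Divide the collar into prisms over the triangles, and subdivide $\Sigma_i'\times\{1\}$ along $\gamma\times\{1\}$. Cone all two-cells outside $\Sigma_i'\times\{0\}$, and then all three-cells. This extends the triangulation over $U_i'$ with $O(t_i+L_i)$ tetrahedra. By \eqref{eq:meridians}, the knot exterior $E=W'\cup U_1'\cup\dots\cup U_p'$ now has a triangulation of the required size.

\emph{Step 5. The cusp.} Put $\nu=\lambda+n\mu$, and measure lengths on $\Sigma_0$. Filling along $\mu$ gives $S^3$, so $|\mu|\le6$ by the $6$-theorem \cite{Agol,Lackenby}. By the choice of $n$, the component of $\nu$ along $\mu$ has length at most $|\mu|/2$. The orthogonal component has length $A_0/|\mu|$. Thus
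\[
|\nu|\le|\mu|/2+A_0/|\mu|.
\]
The parallel $1$-forms on $\Sigma_0$ dual to the basis $(\mu,\nu)$ have norms $|\nu|/A_0$ and $|\mu|/A_0$. Since $|\mu|$ and $A_0$ are bounded below, both norms are bounded, independently of $\epsilon$. Integrate these forms along the images under $\pi_0$ of the edges of $\partial E=\Sigma_0'$. We obtain cocycles that represent $a$ and $a'$ and have values $O(\epsilon)$. If $\epsilon$ was chosen small enough, the triangulation is $n$-adapted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:parabola} to the triangulation of Proposition~\ref{prop:triangulation}. Replacing $-n$ by $\slope(K)$ changes the parabola by at most $\frac18$. This is absorbed in the constant, because $\vol(K)$ is bounded below and $\sys(K)\le1$. The second inequality follows by integration. The claim about the exponent is proved in Proposition~\ref{prop:pretzel} below.
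\end{proof}

The same argument, applied to the second inequality of Theorem~\ref{thm:parabola}, gives
\[
|2\sigma(K)-\slope(K)|=O\big(\vol(K)/\sqrt{\sys(K)}\big).
\]
This improves the exponent in \eqref{eq:DJLT}. For the signature, \cite{DJLT} also contains a refined estimate with explicit correction terms for the short geodesics.

\section{Four-genus, complexity and surgeries}\label{sec:applications}
Let $C$ be a constant for which Theorems~\ref{thm:main} and~\ref{thm:all} hold. For a hyperbolic knot, write $D(K)=\vol(K)/\sqrt{\sys(K)}$.

\begin{corollary}\label{cor:genus}
Every knot satisfies $g_4(K)\ge|\sigma(K)|-\sqrt{2C\,|\sigma(K)|\,c(K)}$. Every hyperbolic knot satisfies
\[
g_4(K)\ge\tfrac12|\slope(K)|-\sqrt{C\,|\slope(K)|\,D(K)}.
\]
\end{corollary}

\begin{proof}
Suppose that $|\Upsilon_K-hP|\le d$ on $[0,2]$, where $h\in\R$ and $d>0$. By \eqref{eq:genus},
\[
g_4(K)\ge\frac{|h|}{2}-\frac{|h|t}{4}-\frac dt\qquad\text{for }0<t\le1.
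\]
If $|h|\ge4d$, take $t=2\sqrt{d/|h|}$ to obtain $g_4(K)\ge|h|/2-\sqrt{|h|d}$. If $|h|<4d$, this inequality is trivial. Now use $h=2\sigma(K)$ and $h=\slope(K)$.
\end{proof}

So when the signature is large compared with $c(K)$, the smooth four-genus is asymptotically at least twice Murasugi's bound $|\sigma|/2$.

\begin{corollary}\label{cor:complexity}
Every knot satisfies $|\Lambda(K)|\le26C\,c(K)$, and every hyperbolic knot satisfies $|\Lambda(K)|\le26C\,D(K)$. In particular, suppose that $K$ is smoothly concordant to a connected sum of algebraic knots whose multiplicity sequences have total length $N$. Then $c(K)\ge N/(26C)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:Lambda}, subtracting a multiple of $P$ from $\Upsilon_K$ does not change the integral that defines $\Lambda(K)$. Moreover, $\int_0^2|3+\pi^2\cos\pi t|\,dt\le26$. The two inequalities now follow from Theorems~\ref{thm:all} and~\ref{thm:main}. For the last claim, $\Lambda$ is a concordance homomorphism, so $\Lambda(K)=N$ by Lemma~\ref{lem:Lambda}.
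\end{proof}

Finally, the integral studied in \cite{BT} locates the exceptional surgeries.

\begin{corollary}
Let $K$ be hyperbolic and let $q\ne0$. If $p/q$-surgery on $K$ is not hyperbolic, then
\[
\left|\frac pq+3\int_0^2\Upsilon_K(t)\,dt\right|\le6+6C\,D(K).
\]
\end{corollary}

\begin{proof}
On the maximal cusp we have $|\mu|\ge1$, so $|p\mu+q\lambda|\ge|p/q+\slope(K)|$. The left-hand side is at most $6$, by the $6$-theorem and geometrization. Apply Theorem~\ref{thm:main}.
\end{proof}

\section{Specific knots}\label{sec:specific}
The first family shows that the systole enters Theorem~\ref{thm:main} with the correct exponent. Let $Q_j$ be the pretzel knot of type $(-2,3,2j+1)$, with $j\ge3$.

\begin{proposition}\label{prop:pretzel}
The knots $Q_j$ have bounded volume, and $\sys(Q_j)$ is comparable to $j^{-2}$. For every $h\in\R$,
\[
\max_{t\in[0,2]}|\Upsilon_{Q_j}(t)-hP(t)|\ge\frac{j-1}{7}.
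\]
Hence $\sqrt{\sys(K)}$ cannot be replaced by $\sys(K)^\beta$ with $\beta<\frac12$ in Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
The knots $Q_j$ are obtained by twisting along one component of the Whitehead sister link, which is hyperbolic; see \cite{GM}. By Thurston's Dehn filling theorem, their volumes are bounded, and for large $j$ the shortest geodesic is the core of the filling. Its length is comparable to $j^{-2}$ by \cite{NZ}.

Next, $Q_j$ is an L-space knot of genus $g=j+2$, with formal semigroup
\[
S=\{0,3,5,\dots,2j+1,2j+2\}\cup\Z_{\ge2j+4}.
\]
Its $\Upsilon$ function is $\max_{0\le m\le2g}\{-2\#(S\cap[0,m))-t(g-m)\}$; see \cite{Tange} for both facts. This gives $\Upsilon_{Q_j}(\frac12)=-\frac{j+2}{2}$ and $\Upsilon_{Q_j}(1)=-(j+1)$. Therefore
\[
\Upsilon_{Q_j}(\tfrac12)-\tfrac34\Upsilon_{Q_j}(1)=\frac{j-1}{4},\qquad\text{whereas}\qquad P(\tfrac12)-\tfrac34P(1)=0.
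\]
So $\Upsilon_{Q_j}-hP$ has absolute value at least $(j-1)/7$ at one of the points $\frac12$ and $1$.
\end{proof}

The second family consists of algebraic knots. Put $q_1=3$ and $q_{j+1}=4q_j+1$. Let $B_1=T_{2,3}$ and $B_{j+1}=(B_j)_{2,q_{j+1}}$. The knot $B_j$ is the link of a branch with characteristic exponents $(2^j;3\cdot2^{j-1},7\cdot2^{j-2},\dots,2^{j+1}-1)$. Its multiplicity sequence is
\[
(2^j,\ 2^{j-1},2^{j-1},\ \dots,\ 4,4,\ 2,2),
\]
which has length $2j-1$.

\begin{proposition}\label{prop:cables}
We have $c(B_j)=O(j)$. Furthermore, $g_4(B_j)/|\sigma(B_j)|\to1$ as $j\to\infty$. For every $h\in\R$, the quantity $|\tau(B_j)-h\sigma(B_j)|$ grows exponentially with $j$.
\end{proposition}

\begin{proof}
Give $B_j$ its cabling framing $2q_j$. With respect to this framing, $B_{j+1}$ is the satellite of $B_j$ with the $(2,1)$-cable pattern. Triangulate the trefoil exterior and the exterior of this pattern once and for all. On each boundary torus, use the one-vertex triangulation whose edges are the meridian, the framing curve and their sum. The exterior of $B_j$ is a union of $j$ such blocks, so $c(B_j)=O(j)$.

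Integrating the inequality of Theorem~\ref{thm:all} and using \eqref{eq:integral}, we get
\[
-2\sigma(B_j)=\sum m_i^2+O(j).
\]
On the other hand, $2\tau(B_j)=2g_4(B_j)=\sum m_i^2-\sum m_i$. Here $\sum m_i^2\ge4^j$ and $\sum m_i=3\cdot2^j-4$. Both remaining claims follow: the difference $\tau-h\sigma$ grows like $2^j$ for $h=-1$, and like $4^j$ for every other $h$.
\end{proof}

Thus the linear bound in Corollary~\ref{cor:complexity} has the correct order, and the coefficient of $|\sigma(K)|$ in Corollary~\ref{cor:genus} cannot be increased. Moreover, no multiple of the signature approximates $\tau$ with an error polynomial in $c(K)$. The values of $\Upsilon$ follow the parabola closely, but its slope at $0$ does not.

\end{document}
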